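\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\normal}{\mathcal{N}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\paragr}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title{Truncated Gaussian Statistics with Constant Sample Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that truncation to a known set of constant mass changes the sample complexity of every statistical problem about a Gaussian by at most a constant factor. In this model a draw from an unknown $\normal(\mu,\Sigma)$ on $\R^d$ is recorded only when it lands in a set $S$. The set is arbitrary, has mass at least $\alpha$, and is accessed through a membership oracle. Existing estimators for unknown $(\mu,\Sigma)$ use about $d^2$ samples, or at least $d$ under sparsity, although many untruncated problems need far fewer.

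We give an algorithm that turns $\poly(1/\alpha)\cdot(n+\log^6(1/\delta))$ truncated samples into $n$ points whose joint law is within total variation distance $\delta$ of $n$ independent untruncated samples. It runs in nearly linear time. Its main component is a particle system in which Gaussian points and truncated points flow in opposite directions, so that each truncated sample is reused many times. We analyze it with a weighted Efron--Stein norm.

As corollaries, for constant $\alpha$, the covariance can be estimated in spectral norm from $O(d/\eps^2)$ truncated samples and entrywise from $O(\log d/\eps^2)$. A bounded-degree Gaussian graphical model with edges of constant strength can be recovered from $O(\log d)$.
\end{abstract}

\section{Introduction}

Data are often filtered before a statistician sees them. A telescope catalogues only the objects that are bright enough, and a lender holds records only on the applicants who passed its screening rules. When the rejected observations leave no trace, the sample is called \emph{truncated}. The resulting bias does not shrink as the sample grows, and methods for correcting it go back to \cite{Gal98,Pea02,Fis31}.

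We consider the basic multivariate model. A vector is drawn from an unknown Gaussian $\normal(\mu,\Sigma)$ on $\R^d$ and is kept only if it lies in a set $S$. For an arbitrary set of constant mass, \cite{DGTZ18} gave a polynomial-time algorithm that learns the Gaussian in total variation from $\tilde O(d^2/\eps^2)$ samples. This is nearly optimal for that task. Much of high-dimensional statistics, however, concerns tasks that are far cheaper than learning the whole distribution. Without truncation, $O(d/\eps^2)$ samples determine $\Sigma$ in spectral norm, $O(\log d/\eps^2)$ determine all of its entries, and logarithmically many determine a sparse dependency graph.

Few guarantees of this kind are available under truncation. When $\Sigma^{-1}$ is sparse, \cite{BDNP21} reduce the number of samples to roughly the number of its nonzero entries, which is at least $d$. When $\Sigma=I$, \cite{CGWY25} test whether $\mu=0$ with $O(\sqrt d/\eps^2)$ samples. The survey \cite{MSB26} lists optimal rates and efficient algorithms for high-dimensional location, scatter and principal component problems with censored or truncated data as largely open. The obstacle is that $S$ couples the coordinates. The bias of a single coordinate may depend on all of $\mu$ and $\Sigma$, which a small sample cannot determine.

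We ask whether truncation makes \emph{any} such task more expensive by a factor that grows with the dimension or with the accuracy. We work under the two standard assumptions.
\begin{description}
\item[Assumption I:] the set $S$ has mass at least $\alpha$ under the unknown Gaussian.
\item[Assumption II:] we can ask whether a given point belongs to $S$.
\end{description}
The answer is negative. We convert $\poly(1/\alpha)\cdot n$ truncated samples into $n$ points that are jointly almost indistinguishable from untruncated samples (Theorem~\ref{thm:main}). Any procedure designed for Gaussian data can then be run unchanged. In the other direction, $O(n/\alpha)$ untruncated samples give $n$ truncated ones by rejection. For constant $\alpha$ the two models are therefore equivalent up to a constant factor in the sample size, uniformly in $d$, $S$, $\mu$ and $\Sigma$. The polynomial in $1/\alpha$ has large degree, and we have not tried to optimize it.

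Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:model} describes the model. Section~\ref{sec:main} states and proves the main theorem, with some proofs deferred to the appendix. Section~\ref{sec:apps} contains the applications.

\paragr{High-Dimensional Estimation and Graphical Models.}
Since the loss is a constant, the usual Gaussian rates carry over without additional logarithms. We obtain spectral, entrywise and effective-rank bounds for the covariance in nearly the same running time as without truncation. We also recover the graph of a Gaussian graphical model from a number of samples logarithmic in $d$, with no assumption on the condition number. See Corollary~\ref{cor:apps}.

\subsection{Overview of the Techniques}

The algorithm keeps a population of points and modifies it by two kinds of moves, neither of which requires knowing $(\mu,\Sigma)$. A \emph{rotation} replaces some points by orthogonal combinations of them whose coefficients sum to one. An \emph{exchange} replaces a point that lies in $S$ by a truncated sample. Both moves preserve a population of independent $\normal(\mu,\Sigma)$ points. Rotations remove every small perturbation of this law except those given by quadratic polynomials. Exchanges remove the quadratic ones, because a nonconstant quadratic cannot be nearly constant on $S$.

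These moves reduce the bias of the population by a constant factor per sweep, and every sweep consumes fresh samples. A sample of size $n$ detects a bias of $1/\sqrt n$, so this approach needs at least $\log n$ sweeps. To obtain a constant overhead we must \emph{reuse} the points that exchanges remove. Such a point is almost a truncated sample, and it is good enough for correcting a population with a larger bias.

We therefore arrange $O(\log(n/\delta))$ populations in a line, as in a countercurrent heat exchanger. Slightly biased Gaussian points enter at the first level and move toward the last, where they are output. Fresh truncated samples enter at the last level and move the other way at a higher rate, carrying the bias back out.

Reuse makes all the points dependent, and controlling this dependence is the main difficulty. We expand the joint density in the Efron--Stein basis. A component receives the weight $1/B$, where $B$ is essentially the sum of $2^{-\text{level}}$ over the points on which it depends. Components that involve only output points then have very large weight. We prove that the weighted norm barely grows, which forces those components to be tiny (Theorem~\ref{thm:grow}).

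This system needs a supply of untruncated points, but it returns more of them than it uses. So it suffices to produce polylogarithmically many at the start. We do this with an entropy argument that yields points of constant accuracy, followed by a spectral gap argument that makes the error exponentially small.

\subsection{Further Related Work}

The likelihood method of \cite{DGTZ18} was extended to exponential families in \cite{LWZ23}, and \cite{KKT25} made its dependence on $1/\alpha$ polynomial. From \cite{DGTZ18} we take the use of the Carbery--Wright inequality to show that a quadratic must vary on $S$. The work closest to ours in its goal is \cite{FKT20}, which generates untruncated samples of a Boolean product distribution when $S$ satisfies a fatness condition. Another line of work removes the oracle and restricts the shape of $S$ \cite{KTZ19,LMZ24,VW26}.

Our exchange step resembles the imputation step of the EM algorithm \cite{DLR77}. Random rotations of a population are Kac's model of a gas \cite{Kac56}, and \cite{BLV14} study its spectral gap in contact with a thermostat. Their thermostat supplies full Gaussians, whereas ours acts only inside $S$.

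To start the system we use the pinning argument of \cite{Mon08,RT12}. We also use the fact that a law whose three-fold product is nearly rotation invariant is nearly Gaussian. Statements of this kind are studied in the testing of bosonic Gaussian states \cite{GWM25}, where dimension-free bounds were obtained recently \cite{BCWW26,IOP26,YPH26}. We include a direct proof of the version that we need (Lemma~\ref{lem:rigid}).

\section{Preliminaries}\label{sec:prelim}

\paragr{Notation.}
The letters $c,C$ denote positive absolute constants, which may change from line to line. For a measure $P$ we write $P(f)=\int f\,dP$, and $P^m$ is the $m$-fold product. For a positive function $a$, the tilted measure $P_a$ has density $a/P(a)$ with respect to $P$. Unmarked norms of functions are $L^2$ norms for the reference measure in use.

\paragr{Distances.}
Let $d_H(P,Q)^2=\int(\sqrt{dP}-\sqrt{dQ})^2$. We use the standard inequalities $\TV\le d_H\le\sqrt{\KL}$, $\TV\le\sqrt{\chi^2}$ and $\int\sqrt{dP\,dQ}\ge e^{-\KL(P\|Q)/2}$.

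\paragr{Orthogonal Decompositions.}
On a product space, let $\E_i$ integrate out coordinate $i$. The Efron--Stein decomposition is the orthogonal sum $f=\sum_I f_I$, where $f_I=\prod_{i\in I}(1-\E_i)\prod_{i\notin I}\E_i f$. For a function $g$ of a standard Gaussian vector, $g_D$ denotes its part of Hermite degree $D$. If $x,z$ are independent standard Gaussians, then $\E[g_D(\rho x+\sqrt{1-\rho^2}z)\mid x]=\rho^Dg_D(x)$.

\paragr{Rotations of a Sample.}
Let $\G_m$ be the group of orthogonal $m\times m$ matrices $U$ with $U\one=\one$. It acts on $X=(x_1,\dots,x_m)\in(\R^d)^m$ by $(UX)_i=\sum_jU_{ij}x_j$. This action preserves $\normal(\mu,\Sigma)^m$ for all $\mu,\Sigma$. A \emph{random rotation} applies a Haar-distributed $U\in\G_m$. The group contains the permutations and, on any three coordinates, the involution $R=\frac23\one\one^T-I_3$. For a mean-zero $g$ and independent standard Gaussians $x_1,x_2,x_3$,
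\begin{equation}\label{eq:tau}
\E\Big[\sum_{i=1}^3 g((RX)_i)\,\Big|\,x_1\Big]=\sum_{D\ge1}\tau_D\,g_D(x_1),\qquad \tau_D=(-\tfrac13)^D+2(\tfrac23)^D .
\end{equation}
Here $\tau_1=\tau_2=1$, and $\tau_D\le5/9$ for $D\ge3$.

\section{Truncated Gaussian Model}\label{sec:model}

Let $\gamma=\normal(\mu,\Sigma)$ be unknown and let $S\subseteq\R^d$ be a Borel set. A \emph{truncated sample} is an independent draw from $\nu=\gamma(\cdot\mid S)$.

\begin{assumption}[\textsc{Survival Probability}]\label{asp:mass}
We know a number $\alpha\in(0,1/2]$ with $\gamma(S)\ge\alpha$.
\end{assumption}

\begin{assumption}[\textsc{Membership Oracle}]\label{asp:oracle}
We can evaluate $\one_S(x)$ at any $x\in\R^d$.
\end{assumption}

Without Assumption~\ref{asp:oracle} the Gaussian is not identifiable \cite{DGTZ18}. A polynomial dependence on $1/\alpha$ is also necessary. For small $\alpha$, the truncations of $\normal(0,1)$ and $\normal(0,4)$ to $[-3\alpha,3\alpha]$ have density ratio $1+O(\alpha^2)$. Telling them apart takes $\Omega(\alpha^{-4})$ truncated samples, but only $O(1)$ untruncated ones.

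Running times count arithmetic operations on real numbers and draws of standard scalar random variables. Our algorithm only forms affine combinations of samples and queries the oracle on them, so it commutes with affine maps. \emph{In the analysis we may therefore assume that $\gamma$ is the standard Gaussian}, after restricting to its affine support if $\Sigma$ is singular.

\section{Generating Untruncated Samples at a Constant Rate}\label{sec:main}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{asp:mass} and~\ref{asp:oracle} hold. There is an algorithm that, given $n\ge1$ and $\delta\in(0,1/2]$, uses at most
\[\poly(1/\alpha)\cdot\big(n+\log^6(1/\delta)\big)\]
truncated samples and outputs $n$ points whose joint law is within total variation distance $\delta$ of $\normal(\mu,\Sigma)^n$. In expectation it makes $n\cdot\poly(1/\alpha,\log(n/\delta))$ oracle calls and runs in time $nd\cdot\poly(1/\alpha,\log(n/\delta))$.
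\end{theorem}

\subsection{Outline of Proof of Theorem~\ref{thm:main}}

The algorithm combines three procedures.
\begin{enumerate}
\item[(a)] \textbf{Seed} produces one point whose law is moderately close to $\gamma$ (Section~\ref{sec:seed}).
\item[(b)] \textbf{Purify} turns seeds into a very accurate sample, at quadratic cost (Section~\ref{sec:purify}).
\item[(c)] \textbf{Grow} enlarges an accurate sample by a constant factor, at linear cost (Section~\ref{sec:grow}). This is the main step.
\end{enumerate}
Both (b) and (c) rest on an inequality for three points, proved in Section~\ref{sec:three}. Section~\ref{sec:proof} puts the pieces together.

\subsection{An Inequality for Three Points}\label{sec:three}

Let $q$ be the orthogonal projection of $L^2(\gamma)$ given by $qg=\nu(g)$ on $S$ and $qg=g$ outside $S$. If a point has density $g$, and we replace it by a truncated sample whenever it lies in $S$, then its new density is $qg$. Note that $\norm{(1-q)g}^2=\gamma(S)\,\mathrm{Var}_\nu(g)$. The next lemma is proved in Appendix~\ref{app:aux}.

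\begin{lemma}\label{lem:anti}
There is $\kappa=c\,\alpha^5\le1$ such that $\norm{(1-q)p}^2\ge\kappa\,\mathrm{Var}_\gamma(p)$ for every polynomial $p$ of degree at most two.
\end{lemma}

\begin{lemma}\label{lem:three}
Let $F\in L^2(\gamma^3)$ be symmetric. Write $F=F_\emptyset+g(x_1)+g(x_2)+g(x_3)+F_+$, where $F_+=\sum_{|I|\ge2}F_I$. Then
\[\kappa\norm g^2\le2\norm{(1-q)g}^2+31\norm{F\circ R-F}^2+31\norm{F_+}^2 .\]
\end{lemma}

\begin{proof}
By \eqref{eq:tau} and $\E[F_+\mid x_1]=0$,
\[\sum_{D\ge3}(\tau_D-1)g_D=\E[F\circ R-F\mid x_1]-\E[F_+\circ R\mid x_1].\]
Hence $\norm{g_{\ge3}}^2\le\frac{81}8(\norm{F\circ R-F}^2+\norm{F_+}^2)$. By Lemma~\ref{lem:anti},
$\kappa\norm{g_{\le2}}^2\le\norm{(1-q)g_{\le2}}^2\le2\norm{(1-q)g}^2+2\norm{g_{\ge3}}^2$.
So $\kappa\norm g^2\le2\norm{(1-q)g}^2+3\norm{g_{\ge3}}^2$, and the claim follows.
\end{proof}

If $F$ depends on additional variables, we apply the lemma for each value of them and integrate.

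\subsection{Generating a Seed}\label{sec:seed}

Set $\eta=\kappa/300$ and $\ell=\log(e/\alpha)$. The procedure has two parameters: an even integer $k\ge6$, and a number $\omega\in(0,1)$ with $1/\omega$ an integer. Let $\beta=\alpha\omega$, and let $a(x)=1$ on $S$ and $a(x)=\beta$ outside $S$.

\paragr{Procedure \textsc{Seed}.}
Let $X$ consist of $k$ truncated samples. Choose $t$ uniformly from $\{1,\dots,k/\omega\}$, repeat the following two steps $t$ times, and output $x_2$.
\begin{enumerate}
\item Replace $x_1$ by a fresh truncated sample.
\item Draw a Haar matrix $U\in\G_k$ and accept it with probability $a((UX)_1)$. Redraw until one is accepted, and then set $X\gets UX$.
\end{enumerate}
Because $a\ge\beta$, the procedure keeps taking in samples even if the population drifts away from $S$. Step~2 needs at most $1/\beta$ trials in expectation. The following lemma is proved in Appendix~\ref{app:seed}.

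\begin{lemma}\label{lem:seed}
For suitable $k,1/\omega\le\poly(1/\alpha)$, the output law $\sigma$ of \textsc{Seed} has a density $p=d\sigma/d\gamma$ with $p\le e^{k\ell}$ and $\sigma(\log_+p)\le\eta/16$.
\end{lemma}

\subsection{Purification of Seeds}\label{sec:purify}

An \emph{exchange step} replaces $x_1$ by a fresh truncated sample if $x_1\in S$, and then in either case applies a random rotation. A \emph{cycle} on $m$ points performs $m$ exchange steps and then discards $x_m$.

\begin{lemma}\label{lem:cycle}
Let $P$ be a $\G_m$-invariant law on $m\ge3$ points, and let $P'$ be the law after one cycle. Then $P'$ is $\G_{m-1}$-invariant and $\chi^2(P'\|\gamma^{m-1})\le e^{-\eta}\chi^2(P\|\gamma^m)$.
\end{lemma}

\begin{proof}
Invariance is clear. We first show that every $\G_m$-invariant $f\in L^2(\gamma^m)$ of mean zero satisfies
\begin{equation}\label{eq:gap}
\kappa\norm f^2\le2m\norm{(1-q_1)f}^2+281\norm{(1-\E_m)f}^2,
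\end{equation}
where $q_1$ is $q$ acting on $x_1$. For $K\subseteq\{4,\dots,m\}$, the function $\sum_{I\subseteq[3]}f_{K\cup I}$ is symmetric and $R$-invariant in $x_1,x_2,x_3$. Apply Lemma~\ref{lem:three} to it, divide by $|K|+1$, and sum over $K$.

Let $w_j=\sum_{|I|=j}\norm{f_I}^2$. By symmetry, this mass is spread equally over the sets of size $j$. A fraction at least $j/m-2(j/m)^2$ of these sets meet $[3]$ in exactly $\{1\}$, and for them $|K|+1=j$. A fraction at most $3(j/m)^2$ meet $[3]$ in two or more elements, and for them $|K|+1\ge j/3$. Since $q_1$ commutes with the decomposition,
\[\frac\kappa m\sum_{j\ge1}\Big(1-\frac{2j}m\Big)w_j\le2\norm{(1-q_1)f}^2+\frac{279}m\sum_j\frac jm\,w_j .\]
As $\sum_j(j/m)w_j=\norm{(1-\E_m)f}^2$, this gives \eqref{eq:gap}.

On invariant densities an exchange step acts as the compression $Q$ of $q_1$ to the invariant functions. Thus $0\preceq Q\preceq1$ and $\langle f,(1-Q)f\rangle=\norm{(1-q_1)f}^2$. Let $f_0=dP/d\gamma^m-1$, which we may assume is in $L^2$, and let $f=Q^mf_0$. The inequality $1-z^{2m}\ge2m(1-z)z^{2m}$ on $[0,1]$ gives $\norm{f_0}^2-\norm f^2\ge2m\norm{(1-q_1)f}^2$. Together with \eqref{eq:gap},
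\[\norm{f_0}^2-\norm{\E_mf}^2\ge2m\norm{(1-q_1)f}^2+\norm{(1-\E_m)f}^2\ge\tfrac\kappa{281}\norm{\E_mf}^2 .\]
Finally, $\norm{\E_mf}^2=\chi^2(P'\|\gamma^{m-1})$ and $1+\kappa/281\ge e^\eta$.
\end{proof}

\paragr{Procedure \textsc{Purify}$(n,\delta)$.}
Let $M=2n+2\lceil4k\ell\log(4/\delta)/\eta\rceil$. Draw $M$ independent seeds, apply a random rotation, run $M/2$ cycles, and output the first $n$ points.

\begin{lemma}\label{lem:purify}
The output of \textsc{Purify}$(n,\delta)$ is within total variation distance $\delta$ of $\gamma^n$. The procedure uses at most $\poly(1/\alpha)\cdot(n+\log(1/\delta))^2$ truncated samples.
\end{lemma}

\begin{proof}
Let $\theta=1/(k\ell)$. By Lemma~\ref{lem:seed} we have $0\le\theta\log_+p\le1$, so $\sigma(e^{\theta\log_+p})\le1+2\theta\cdot\eta/16\le e^{\theta\eta/8}$. By Markov's inequality, the seeds satisfy $\prod_ip(x_i)\le e^{\eta M/4}$ except with probability $e^{-\theta\eta M/8}\le\delta/4$. Conditioned on this event their density is at most $2e^{\eta M/4}$. The same number bounds the $\chi^2$-divergence after the rotation. By Lemma~\ref{lem:cycle}, the cycles reduce it to at most $2e^{-\eta M/4}\le\delta^2/8$. The total error is below $\delta$. The seeds use at most $M(k+k/\omega)$ samples and the cycles at most $M^2$.
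\end{proof}

\subsection{Growing a Sample by Countercurrent Exchange}\label{sec:grow}

We fix the following parameters, all of them polynomial in $\alpha$ or $1/\alpha$:
\[\Gamma=400/\kappa,\qquad r=4000\,\Gamma,\qquad m=\lceil(25600\,r^2/\alpha)^2\rceil,\qquad \eps=8r/m .\]
They are chosen so that
\begin{equation}\label{eq:params}
\sum_{s\ge1}\frac r{ms^2}\le\frac\eps4\qquad\text{and}\qquad\frac{\eps^2}\alpha\le\frac1{400\,m^{3/2}} .
\end{equation}

\paragr{Procedure \textsc{Grow}$(n,L)$.}
Each level $s=1,\dots,L$ has a \emph{free pool} and a \emph{truncated pool}, each with $m_s=ms^2$ positions. Free pools are filled with draws from $\gamma$, and truncated pools with draws from $\nu$. There is also an output queue of length $n$. The following moves occur at the rings of independent Poisson clocks. Positions are always chosen uniformly within their pools.
\begin{enumerate}
\item \emph{Collision} (rate $\Gamma$ at each level). Apply $R$ to three distinct points of the free pool.
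\item \emph{Swap} (rate $\Gamma$ at each level). Choose $x$ in the free pool and $y$ in the truncated pool. Swap them if $x\in S$.
\item \emph{Refresh} (rate $r/m_s$ at level $s$). Replace a point of the free pool by a draw from $\gamma$.
\item \emph{Forward shift} (rate $1$). Choose a position in every free pool. The point chosen at level $s$ moves to the position chosen at level $s+1$. The point chosen at level $L$ enters the queue, whose oldest entry is dropped. The position at level $1$ receives a draw from $\nu$ with probability $\eps$, and a draw from $\gamma$ otherwise.
\item \emph{Backward shift} (rate $\Gamma$). Choose a position in every truncated pool. The point chosen at level $s$ moves to the position chosen at level $s-1$. The point chosen at level $1$ is dropped, and the position at level $L$ receives a draw from $\nu$.
\end{enumerate}
At time $T=(1+\eps/8)n$ we output the queue. If a supply of samples runs out, or the queue is not yet full, we output arbitrary points.

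\begin{theorem}\label{thm:grow}
Let $n\ge4mL^3/\eps$. Given $\lfloor(1-\eps/4)n\rfloor$ independent draws from $\gamma$ and $\lceil4\Gamma n\rceil$ truncated samples, the output of \textsc{Grow}$(n,L)$ is within total variation distance
\[2(n+1)^{3/2}\,2^{-L/2}+3e^{-c\eps^2n}\]
of $\gamma^n$.
\end{theorem}

\begin{proof}
We first let the supplies be unlimited and fill the queue initially with independent draws from $\gamma$. The reference measure $\Pi$ is the product of $\gamma$ over the free positions and the queue, and of $\nu$ over the truncated positions. Let $f$ be the density of the state at time $t$ with respect to $\Pi$. It equals $1$ at time $0$, and it is always symmetric within each pool. It satisfies
\[\frac{df}{dt}=\sum_{\text{moves}}\text{rate}\cdot\E[(V-1)f],\]
where $V$ is the bounded operator by which a move acts on densities and $\E$ averages over the chosen positions.

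\paragr{The weighted norm.}
Let $v_s=2^{-s}$, and regard the queue as level $L+1$. For a set $I$ of positions, let $M_s(I)$ be the number of its elements at level $s$. Define
\[B(I)=v_{L+1}+\sum_{s=1}^{L+1}v_sM_s(I),\qquad \langle f,g\rangle_*=\sum_I\frac{\langle f_I,g_I\rangle}{B(I)},\qquad b=(n+1)v_{L+1}.\]
We will prove
\begin{equation}\label{eq:lyap}
\frac d{dt}\norm f_*^2\le2b\,\norm f_*^2 .
\end{equation}
A move contributes $2\langle f,(V-1)f\rangle_*$ to this derivative per unit of rate. By symmetry we may fix its positions.

At level $s$, fix three free positions $1,2,3$ and one truncated position $4$, holding $x_1,x_2,x_3,y$. Let $V_c$ be the collision on $1,2,3$, and let $V_x$ be the swap on $1,4$. For a set $K$ of positions disjoint from $[4]$, write
\[F^K=\sum_{I\subseteq[4]}f_{K\cup I}=f_K+\sum_{i=1}^3g^K(x_i)+h^K(y)+F^K_+,\qquad u_K=\frac{v_s}{(B(K)+v_s)^2},\]
where $F_+^K$ collects the terms with $|I|\ge2$. We suppress the dependence on the variables in $K$. Define
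\begin{align*}
\mathsf C_s&=\sum_Ku_K\norm{(V_c-1)F^K}^2,&
\mathsf X_s&=\sum_Ku_K\norm{(V_x-1)F^K}^2,&
\mathsf P_s&=\sum_Ku_K\norm{F^K_+}^2,\\
\mathsf G_s&=\sum_{I\ni1}\frac{v_s\norm{f_I}^2}{B(I)^2},&
\mathsf H_s&=\sum_{I\ni4}\frac{v_s\norm{f_I}^2}{B(I)^2},&
\mathsf Z_s&=\sum_{I\ni1}\frac{\norm{f_I}^2}{B(I)} .
\end{align*}

\paragr{Collisions and swaps.}
Each of $V_c,V_x$ is composition with a measure-preserving involution of the four positions. Fix one of them and a set $K$. Put $F=F^K$, $\Delta=(V-1)F$ and $W=1/(B(K)+v_s)$. Then $\Delta$ only has components $K\cup I$ with $\emptyset\ne I\subseteq[4]$, and $2\langle F,\Delta\rangle=-\norm\Delta^2$. The weight of such a component is $W$ if $|I|=1$. Otherwise it differs from $W$ by at most $3v_sW^2=3u_K$. Since $W\ge u_K$,
\[2\langle F,\Delta\rangle_*\le-W\norm\Delta^2+6u_K\norm{F_+}\norm\Delta\le u_K\big(-\tfrac12\norm\Delta^2+18\norm{F_+}^2\big).\]
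So the two moves at level $s$ contribute at most $-\frac\Gamma2(\mathsf C_s+\mathsf X_s)+36\,\Gamma\,\mathsf P_s$.

\paragr{Refreshes.}
Here $V=\E_1$, and the contribution of level $s$ is $-2r\mathsf Z_s/m_s$.

\paragr{Shifts.}
We use $2\langle f,(V-1)f\rangle_*\le\norm{Vf}_*^2-\norm f_*^2$. For a set $I$, let $z(I)\le B(I)$ be the sum of $v_s$ over the levels $s\le L$ whose chosen position lies in $I$.

A backward shift annihilates $f_I$ if $I$ contains the dropped position. Otherwise it relabels $I$, injectively, as a set $I'$ with $B(I')=B(I)+z(I)$. For $0\le z\le B$ we have $\frac1{B+z}\le\frac1B-\frac z{2B^2}$. So backward shifts contribute at most $-\frac\Gamma2\sum_s\mathsf H_s$.

A forward shift either annihilates $f_I$ or relabels $I$ as a set $I'$ with $B(I')=B(I)-z(I)/2$. It then multiplies by the density $1+\eps\psi$ of the new point, where $\psi=d\nu/d\gamma-1$ has mean zero and $\norm\psi^2\le1/\alpha$. The term with $\psi$ is indexed by $I'$ together with a position at level $1$, so its weight is $1/(B(I')+\frac12)\le2/(B(I)+1)$. Also $\frac1{B-z/2}\le\frac1B+\frac z{B^2}$. So forward shifts contribute at most
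\[\sum_s\mathsf G_s+\mathsf S,\qquad\text{where}\quad\mathsf S=\frac{2\eps^2}\alpha\sum_I\frac{\norm{f_I}^2}{B(I)+1}.\]
Adding all contributions,
\begin{equation}\label{eq:sum}
\frac d{dt}\norm f_*^2\le\mathsf S+\sum_{s=1}^L\Big[\mathsf G_s-\frac\Gamma2(\mathsf C_s+\mathsf X_s+\mathsf H_s)+36\,\Gamma\,\mathsf P_s-\frac{2r}{m_s}\mathsf Z_s\Big].
\end{equation}

\paragr{Bounding $\mathsf G_s$.}
Fix $K$ and omit it from the notation. We have
\[(V_x-1)F=\one_S(x_1)\big(g(y)-g(x_1)\big)+\one_S(x_1)\big(h(x_1)-h(y)\big)+(V_x-1)F_+ .\]
The first term has norm $\sqrt2\norm{(1-q)g}$. The other two have norms at most $\sqrt2\norm h$ and $2\norm{F_+}$. Hence
\[2\norm{(1-q)g}^2\le3\norm{(V_x-1)F}^2+6\norm h^2+12\norm{F_+}^2 .\]
Now apply Lemma~\ref{lem:three} to $\E_4F$, noting that $\E_4$ is a contraction that commutes with $V_c$. We get
\[\kappa\norm g^2\le43\big(\norm{(V_c-1)F}^2+\norm{(V_x-1)F}^2+\norm h^2+\norm{F_+}^2\big).\]
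Multiply by $u_K$ and sum. Since $\mathsf G_s\le\sum_Ku_K\norm{g^K}^2+\mathsf P_s$ and $\sum_Ku_K\norm{h^K}^2\le\mathsf H_s$,
\begin{equation}\label{eq:G}
\kappa\,\mathsf G_s\le50(\mathsf C_s+\mathsf X_s+\mathsf H_s+\mathsf P_s).
\end{equation}

\paragr{Bounding $\mathsf P_s$.}
For $I\subseteq[4]$ we have $u_K\le16v_s/B(K\cup I)^2$. Each of the six pairs in $[4]$ contains a free position, so by symmetry it suffices to consider pairs $\{1,j\}$. Average over the at least $m_s/2$ choices of $j$ in its pool, and use $v_sM_s(I)\le B(I)$:
\[\sum_{I\supseteq\{1,j\}}\frac{v_s\norm{f_I}^2}{B(I)^2}\le\frac2{m_s}\sum_{I\ni1}\frac{v_sM_s(I)\norm{f_I}^2}{B(I)^2}\le\frac{2\mathsf Z_s}{m_s}.\]
Thus $\mathsf P_s\le192\,\mathsf Z_s/m_s$. By this and \eqref{eq:G}, the bracket in \eqref{eq:sum} is at most
\[-\mathsf G_s-\mathsf H_s+(37\,\Gamma-r/96)\,\mathsf P_s\le-\mathsf G_s-\mathsf H_s .\]
Using symmetry within the pools once more, we obtain
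\begin{equation}\label{eq:terms}
\frac d{dt}\norm f_*^2\le\sum_I\norm{f_I}^2\left(\frac{2\eps^2}{\alpha(B(I)+1)}-\frac{A(I)}{B(I)^2}\right),\qquad A(I)=\sum_{s=1}^L\frac{v_sM_s(I)}{m_s}.
\end{equation}

\paragr{Proof of \eqref{eq:lyap}.}
Fix $I$ and omit it from the notation. If $B<2b$, the factor in parentheses in \eqref{eq:terms} is at most $1\le2b/B$. If $B\ge2b$, then $\sum_{s\le L}v_sM_s\ge B/2$. By H\"older's inequality, $M_s\le2m_s$ and $\sum_{s\ge1}s^62^{-s}=9366$,
\[(B/2)^3\le A^2\sum_{s\le L}v_sM_sm_s^2\le18732\,m^3A^2 .\]
Therefore
\[\frac A{B^2}\ge\frac1{400\,m^{3/2}\sqrt B}\ge\frac2{400\,m^{3/2}(B+1)},\]
and the factor is nonpositive by \eqref{eq:params}. This proves \eqref{eq:lyap}.

\paragr{The law of the queue.}
The component $f_\emptyset=1$ always contributes $1/v_{L+1}$ to $\norm f_*^2$, and at time $0$ it is the only component. Every subset $I$ of the queue has $B(I)\le b$. So at time $T\le2n$ the $\chi^2$-divergence of the queue from $\gamma^n$ is
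\[\sum_{\emptyset\ne I\subseteq\text{queue}}\norm{f_I}^2\le b\cdot\frac{e^{2bT}-1}{v_{L+1}}\le(n+1)(e^{4bn}-1).\]
We may assume $4(n+1)^32^{-L}\le1$, since otherwise the theorem is trivial. Then $4bn\le1$, and the divergence is at most $4(n+1)^32^{-L}$. This gives the first error term.

\paragr{The supplies.}
Filling the pools takes at most $mL^3\le\eps n/4$ samples of each kind. The number of forward shifts is Poisson with mean $(1+\eps/8)n$. By \eqref{eq:params}, the number of later draws from $\gamma$ is Poisson with mean at most $(1-3\eps/4)T\le(1-5\eps/8)n$. The number of later draws from $\nu$ is Poisson with mean at most $2\Gamma n$. Except with probability $3e^{-c\eps^2n}$, these three numbers are respectively at least $n$, at most $(1-\eps/2)n$, and at most $3\Gamma n$. On that event the supplies suffice and the initial contents of the queue are gone, so the real procedure has the same output.
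\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $L=\lceil C\log(n/\delta)\rceil$ and $n_*=\lceil4mL^3/\eps\rceil$. Put $n_0=n$ and $n_{i+1}=\lfloor(1-\eps/4)n_i\rfloor$. Let $j\le n$ be the first index with $n_j\le n_*$. We run \textsc{Purify}$(n_j,\delta/2)$ and then \textsc{Grow}$(n_i,L)$ for $i=j-1,\dots,0$. Each call uses fresh truncated samples, and takes the previous output as its supply of draws from $\gamma$.

We have $\eps^2n_*\ge L$. So for $C$ large enough, the error in Theorem~\ref{thm:grow} is at most $\delta/(2n)$ in every call. A randomized map does not increase total variation distance, so the errors add up to at most $\delta$.

The calls to \textsc{Grow} use $\sum_i\lceil4\Gamma n_i\rceil=O(\Gamma n/\eps)$ truncated samples. By Lemma~\ref{lem:purify}, \textsc{Purify} uses $\poly(1/\alpha)L^6$, and $L^6=O(n+\log^6(1/\delta))$. A call to \textsc{Grow}$(n_i,L)$ performs $O(\Gamma Ln_i)$ vector operations and oracle calls in expectation. \textsc{Purify} performs $\poly(1/\alpha,L)$. \qed

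\subsection{Full Description of the Algorithm}

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Algorithm 1.} Input: $n$, $\delta$, $\alpha$, truncated samples, and a membership oracle.
\begin{enumerate}
\item Compute $L$ and the sizes $n=n_0>n_1>\dots>n_j$ of Section~\ref{sec:proof}.
\item $Y\gets\textsc{Purify}(n_j,\delta/2)$, with seeds drawn by \textsc{Seed}.
\item For $i=j-1,\dots,0$, set $Y\gets\textsc{Grow}(n_i,L)$, taking the draws from $\gamma$ one by one from the previous $Y$.
\item Return $Y$.
\end{enumerate}
\end{minipage}}
\end{center}

\section{High-Dimensional Estimation and Graphical Models}\label{sec:apps}

Suppose that a procedure succeeds with probability $1-\delta'$ on $n$ untruncated samples. Then it succeeds with probability $1-\delta'-\delta$ on the output of Algorithm~1. This holds for estimators, tests and confidence sets alike. We record four instances. In this section $\eps\in(0,1)$ is the desired accuracy.

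\begin{corollary}\label{cor:apps}
Let Assumptions~\ref{asp:mass} and~\ref{asp:oracle} hold, with $d\ge2$ and $\Sigma\succ0$. Each of the following tasks can be solved with probability $0.9$ from $\poly(1/\alpha)\cdot n$ truncated samples.
\begin{enumerate}
\item With $n=d/\eps^2$: find $\hat\mu,\hat\Sigma$ with $\norm{\Sigma^{-1/2}(\hat\mu-\mu)}_2\le\eps$ and $(1-\eps)\Sigma\preceq\hat\Sigma\preceq(1+\eps)\Sigma$.
\item With $n=\log d/\eps^2$: find $\hat\mu,\hat\Sigma$ with $|\hat\mu_i-\mu_i|\le\eps\sqrt{\Sigma_{ii}}$ and $|\hat\Sigma_{ij}-\Sigma_{ij}|\le\eps\sqrt{\Sigma_{ii}\Sigma_{jj}}$ for all $i,j$.
\item With $n=\rho/\eps^2$, given a bound $\rho\ge\mathrm{tr}(\Sigma)/\norm\Sigma_{\rm op}$: find $\hat\Sigma$ with $\norm{\hat\Sigma-\Sigma}_{\rm op}\le\eps\norm\Sigma_{\rm op}$.
\item With $n=\Delta\log d/\theta^2$: find the support of $\Theta=\Sigma^{-1}$, given that each row has at most $\Delta$ nonzero off-diagonal entries and that each of them satisfies $|\Theta_{ij}|\ge\theta\sqrt{\Theta_{ii}\Theta_{jj}}$.
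\end{enumerate}
\end{corollary}

\begin{proof}
Generate $Cn$ points by Theorem~\ref{thm:main} with $\delta=0.01$. Differences of disjoint pairs, divided by $\sqrt2$, give centered samples. Items 1 and 2 are the standard bounds for the empirical mean and covariance of Gaussian data. Item 3 follows from the bound $\E\norm{\hat\Sigma-\Sigma}_{\rm op}\le C\norm\Sigma_{\rm op}(\sqrt{\rho/N}+\rho/N)$ for the empirical covariance of $N$ centered Gaussian samples \cite{KL17}. For item 4, the estimator of \cite{MVL20} recovers the support with probability $0.99$ from $O(\Delta\log d/\theta^2)$ Gaussian samples.
\end{proof}

The first three algorithms run in polynomial time, and the fourth does for fixed $\Delta$. Since $S=\R^d$ is allowed, every untruncated lower bound applies to the truncated problem as well.

\appendix

\section{Proofs Omitted from the Main Text}

Throughout the appendix $\gamma$ is the standard Gaussian on $\R^d$.

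\subsection{Useful Gaussian Inequalities}

\begin{theorem}[\cite{CW01}]\label{thm:cw}
If $p\ne0$ is a polynomial of degree at most two, then $\gamma(|p|\le z\norm p)\le C\sqrt z$ for all $z>0$.
\end{theorem}

\begin{theorem}[Special case of Theorem 1 of \cite{CDP15}]\label{thm:holder}
Let $X\sim\gamma^k$, and let $u_1,\dots,u_k\in\R^k$ be unit vectors with $\sum_iu_iu_i^T\preceq zI$. Then for every Borel set $A$,
\[\Pr\Big[\sum_ju_{ij}x_j\in A\text{ for all }i\Big]\le\gamma(A)^{k/z}.\]
\end{theorem}

\subsection{Auxiliary Lemmas}\label{app:aux}

\begin{proof}[Proof of Lemma~\ref{lem:anti}]
Let $p'=p-\nu(p)$, so that $\norm{p'}^2\ge\mathrm{Var}_\gamma(p)$. By Theorem~\ref{thm:cw}, $|p'|\ge c\alpha^2\norm{p'}$ outside a set of mass $\alpha/2$. Hence $\norm{(1-q)p}^2=\int_S(p')^2\,d\gamma\ge\frac\alpha2c^2\alpha^4\norm{p'}^2$.
\end{proof}

\begin{lemma}\label{lem:ident}
Let $a:\R^d\to(0,1]$ satisfy $\gamma(a)\ge\alpha$. Every nondegenerate Gaussian $\gamma'$ satisfies $\TV(\gamma',\gamma)\le C\alpha^{-2}\,\TV(\gamma'_a,\gamma_a)$.
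\end{lemma}

\begin{proof}
Let $\Delta=\TV(\gamma'_a,\gamma_a)$. We may assume $\Delta\le c\alpha^2$ for a small $c$. Write $d\gamma'_a/d\gamma_a=e^p$, where $p$ is a polynomial of degree at most two. Then $\gamma_a(|e^p-1|)=2\Delta$, so $|p|\le8\Delta$ with $\gamma_a$-probability at least $1/2$. As $\gamma_a\le\gamma/\alpha$, this event has $\gamma$-probability at least $\alpha/2$. Theorem~\ref{thm:cw} gives $\norm p\le C\Delta/\alpha^2$.

Gaussian hypercontractivity gives $\norm p_{L^j}\le j\norm p$ for $j\ge1$. Since $\norm p$ is small, $\gamma(e^{2|p|})\le4$. Finally $d\gamma'/d\gamma=e^p/\gamma(e^p)$, so $\TV(\gamma',\gamma)\le\gamma(|e^p-1|)\le\gamma(|p|e^{|p|})\le2\norm p$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $\rho$ be a law with a density, and suppose that $\int\sqrt{d\rho\,d\gamma}\ge b>0$. Suppose that $\rho^3$ and its image under $R$ are within Hellinger distance $\xi\le b^3/50$. Then $d_H(\rho,\gamma')\le8\xi/b^2$ for some nondegenerate Gaussian $\gamma'$.
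\end{lemma}

\begin{proof}
Let $\gamma'$ maximize $b_0=\int\sqrt{d\rho\,d\gamma'}$ over nondegenerate Gaussians, so that $b_0\ge b$. A maximizer exists. Indeed, the square root of a Gaussian density depends smoothly on the parameters as an element of $L^2(dx)$. It tends weakly to zero when the mean is unbounded or an eigenvalue of the covariance tends to $0$ or $\infty$, since its integral over each ball then tends to zero.

Choose affine coordinates in which $\gamma'$ is standard. This change commutes with $R$. Write $\varphi=\sqrt{d\rho/d\gamma'}=b_0+g$ in $L^2(\gamma')$. At the maximum, $\varphi$ is orthogonal to all scores of the Gaussian family. These span the mean-zero polynomials of degree at most two, so $g=g_{\ge3}$.

Let $F=\varphi^{\otimes3}$. Then $\norm{F\circ R-F}\le\xi$, and
\[F=b_0^3+b_0^2\sum_ig(x_i)+F_+,\qquad F_+=b_0\sum_{i<j}g(x_i)g(x_j)+g(x_1)g(x_2)g(x_3).\]
By \eqref{eq:tau},
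\[b_0^2\sum_{D\ge3}(\tau_D-1)g_D=\E[F\circ R-F\mid x_1]-\E[F_+\circ R\mid x_1].\]
Rotation and conditional expectation preserve the total Hermite degree. The part of $F_+$ of degree at most $D$ involves only $g_{\le D-3}$. So the numbers $N_D=\norm{g_{\le D}}$ satisfy
\[\tfrac49b_0^2N_D\le\xi+N_{D-3}^2\sqrt{3b_0^2+N_{D-3}^2}.\]
Put $N=5\xi/b_0^2\le b_0/10$. We have $N_0=N_1=N_2=0$. If $N_{D-3}\le N$, the right side is at most $\xi+2b_0N^2\le2\xi$, and so $N_D\le N$. By induction $\norm g\le N$. Thus $d_H(\rho,\gamma')^2=2(1-b_0)\le2(1-b_0^2)=2\norm g^2\le50\xi^2/b^4$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $\lambda$ be a $\G_k$-invariant law, $k\ge6$, with $d\lambda/d\gamma^k\le H^k$. If $\gamma(A)\le e^{-z}$, then $\lambda(x_2\in A)\le19He^{-c\sqrt z}$.
\end{lemma}

\begin{proof}
Let $u$ be a row of a Haar matrix in $\G_k$, and let $G(X)=\Pr_u[\sum_ju_jx_j\in A]$. Then
\[\lambda(x_2\in A)=\lambda(G)\le\lambda(G^k)^{1/k}\le H\,\gamma^k(G^k)^{1/k}.\]
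Expand $G^k$ using independent copies $u_1,\dots,u_k$ of $u$. By Theorem~\ref{thm:holder},
\[\gamma^k(G^k)\le e^{-k\sqrt z}+\Pr\Big[\Big\|\sum_iu_iu_i^T\Big\|_{\rm op}>\sqrt z\Big].\]
We have $u=\one/k+\sqrt{1-1/k}\,w$, where $w$ is uniform on the unit sphere of $\one^\perp$. Hence $\E e^{ck\langle u,v\rangle^2}\le2$ for every unit vector $v$. The operator norm is at most twice the maximum of $\sum_i\langle u_i,v\rangle^2$ over a $1/4$-net of size $9^k$. So the last probability is at most $18^ke^{-ck\sqrt z/2}$. Taking $k$-th roots proves the lemma.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:seed}}\label{app:seed}

Let $J=k/\omega$ and $\pi=\gamma_a\otimes\gamma^{k-1}$. Let $\pi_t$ be the law of $X$ after $t$ iterations, and let $f_t=d\pi_t/d\pi$. Note that $\gamma(a)\ge\alpha$ and $d\nu/d\gamma_a\le\gamma(a)/\gamma(S)\le1+\omega$.

\paragr{Density and entropy.}
We have $f_0\le(1+\omega)\alpha^{1-k}\le\alpha^{-k}$. Step~1 averages the density over $x_1$ and multiplies it by $d\nu/d\gamma_a$. Step~2 resamples $X$ from $\pi$ conditioned on its $\G_k$-orbit, so it replaces the density by its conditional expectation given the orbit. Hence for $1\le t\le J$ the function $f_t$ is $\G_k$-invariant, and
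\[f_t\le\alpha^{-k}(1+\omega)^J\le e^{k\ell}.\]
This already gives $p\le e^{k\ell}$.

Let $D_t=\E_{\pi_t}\KL(\pi_t(x_1\mid x_2,\dots,x_k)\,\|\,\gamma_a)$. The chain rule and data processing give $\KL(\pi_{t+1}\|\pi)\le\KL(\pi_t\|\pi)-D_t+\omega$. Summing over $t$,
\begin{equation}\label{eq:diss}
\frac1J\sum_{t=1}^JD_t\le\frac{k\ell}J+\omega\le2\omega\ell .
\end{equation}

Fix $t\in[J]$, and let $\lambda$ be the invariant law proportional to $f_t\,\gamma^k$. Since $\pi(f_t)=1$ and $a\le1$, we have $\gamma^k(f_t)\ge\alpha$. So $d\lambda/d\gamma^k\le e^{2k\ell}$. The law $\pi_t$ is the tilt of $\lambda$ by $a(x_1)$, and therefore $\pi_t\le\lambda/\beta$.

\paragr{Pinning.}
Let $Z_j$ denote the last $j$ points. Let $\rho$ be the law of $x_1$ given $Z_j$ under $\lambda$, and put $e_j=\E_\lambda\KL(\rho\|\gamma)$. By exchangeability, the $e_j$ are nondecreasing and $\sum_{j<k}e_j=\KL(\lambda\|\gamma^k)\le2k\ell$. Hence $e_{k/2+1}\le6\ell$. The chain rule also gives
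\[\E_\lambda\KL\big(\lambda(x_1,x_2,x_3\mid Z_j)\,\|\,\rho^3\big)=e_{j+1}+e_{j+2}-2e_j\le2(e_{j+2}-e_j).\]
Choose $j$ uniformly from $\{0,\dots,k/2-1\}$. The average of the right side is at most $48\ell/k$.

The density of $Z_j$ with respect to $\gamma^j$ is below $e^{-k}$ with $\lambda$-probability at most $e^{-k}$. Otherwise the other $k-j\ge k/2$ points have conditional density at most $e^{2k\ell+k}$. In that case $\KL(\rho\|\gamma)\le6\ell$, because relative entropy with respect to a product measure is superadditive.

Put $b=e^{-3\ell}$ and $\xi=\beta b^3\sqrt\omega/100$. Call $(j,Z_j)$ \emph{good} if
\[\KL(\rho\|\gamma)\le6\ell\qquad\text{and}\qquad\KL\big(\lambda(x_1,x_2,x_3\mid Z_j)\,\|\,\rho^3\big)\le\xi^2 .\]
By Markov's inequality and $\pi_t\le\lambda/\beta$, the pair fails to be good with $\pi_t$-probability at most $49\ell/(\beta k\xi^2)$. We take $k$ to be the least even integer that makes this at most $\sqrt\omega$.

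\paragr{Closeness in total variation.}
Fix a good pair. The conditional law of $(x_1,x_2,x_3)$ under $\lambda$ is $R$-invariant, so $\rho^3$ is within Hellinger distance $2\xi$ of its image under $R$. Also $\int\sqrt{d\rho\,d\gamma}\ge b$. By Lemma~\ref{lem:rigid} there is a Gaussian $\gamma'$ with
\[\TV\big(\lambda(x_1,x_2\mid Z_j),\ \gamma'\otimes\gamma'\big)\le\xi+32\xi/b^2\le33\xi/b^2 .\]
Tilting two laws by a function with values in $[\beta,1]$ multiplies their total variation distance by at most $2/\beta$. Hence
\[\TV\big(\pi_t(x_1,x_2\mid Z_j),\ \gamma'_a\otimes\gamma'\big)\le66\xi/(\beta b^2)\le\sqrt\omega .\]
Lemma~\ref{lem:ident} now yields
\[\TV\big(\pi_t(x_2\mid Z_j),\gamma\big)\le\sqrt\omega+C\alpha^{-2}\Big(\sqrt\omega+\TV\big(\pi_t(x_1\mid Z_j),\gamma_a\big)\Big).\]
By convexity, the last distance has $\pi_t$-expectation at most $\sqrt{D_t}$. Averaging over $Z_j$, $j$ and $t$, and using \eqref{eq:diss}, we obtain
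\begin{equation}\label{eq:seedtv}
\TV(\sigma,\gamma)\le C\alpha^{-2}\sqrt{\omega\ell}.
\end{equation}

\paragr{The logarithmic moment.}
We have $\gamma(p>e^z)\le e^{-z}$. Applying Lemma~\ref{lem:tail} to $\lambda$ for each $t$ gives $\sigma(p>e^z)\le19e^{2\ell}\beta^{-1}e^{-c\sqrt z}$. For $z_0\ge0$ we also have $p\min(\log_+p,z_0)\le(1+z_0)(p-1)_+$. Therefore
\[\sigma(\log_+p)\le(1+z_0)\,\TV(\sigma,\gamma)+\frac{19e^{2\ell}}\beta\int_{z_0}^\infty e^{-c\sqrt z}\,dz .\]
Take $z_0=C\log^2(1/(\alpha\omega))$ with $C$ large. Since $\eta=c\alpha^5$, the second term is at most $\eta/32$. By \eqref{eq:seedtv}, the first term is at most $\eta/32$ when $1/\omega=\lceil C\alpha^{-30}\rceil$ for a large enough $C$. With this choice $k\le\poly(1/\alpha)$, which proves the lemma. \qed

\end{document}
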